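\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{On coloring graphs with no large clique subdivision}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A $K_t$-subdivision is obtained from the complete graph on $t$ vertices by replacing its edges with internally disjoint paths. By a theorem of Bollob\'as and Thomason and of Koml\'os and Szemer\'edi, graphs with no $K_t$-subdivision have chromatic number $O(t^2)$. Fox, Lee, and Sudakov conjectured that this can be improved to $O(t^2/\ln t)$, the order attained by random graphs. We prove their conjecture, and show that the same bound holds for the list chromatic number.
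\end{abstract}

\section{Introduction}

For a graph $G$, let $\chi(G)$ be its chromatic number. Its \emph{list chromatic number} $\chi_\ell(G)$ is the least $\Lambda$ such that $G$ can be properly colored whenever each vertex must take its color from its own list of $\Lambda$ colors. Thus $\chi(G)\le\chi_\ell(G)$.

\begin{definition}
A \emph{$K_t$-subdivision} consists of $t$ \emph{branch vertices} and a path joining each pair of them, such that no internal vertex of one path lies on another. We write $\sigma(G)$ for the largest $t$ such that $G$ contains a $K_t$-subdivision.
\end{definition}

Haj\'os conjectured that $\chi(G)\le\sigma(G)$. Catlin \cite{Cat} disproved this, and Erd\H{o}s and Fajtlowicz \cite{EF} showed that almost all graphs are counterexamples. Indeed, in a typical graph on $\lfloor t^2/10\rfloor$ vertices, any $t$ vertices span at least $t^2/5$ nonadjacent pairs, so there is no room for a $K_t$-subdivision. Yet its independent sets have size $O(\ln t)$. In the other direction, Bollob\'as and Thomason \cite{BT} and Koml\'os and Szemer\'edi \cite{KS} proved that graphs with no $K_t$-subdivision have average degree $O(t^2)$. So there are constants $c,c'>0$ with
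\[
  \frac{ct^2}{\ln t}\le \max\{\chi(G):\sigma(G)<t\}\le c't^2 .
\]

Fox, Lee, and Sudakov \cite{FLS} proved that every $n$-vertex graph satisfies $\chi(G)/\sigma(G)=O(\sqrt n/\ln n)$, as Erd\H{o}s and Fajtlowicz had predicted. It follows that the lower bound above is tight among graphs with $O(t^2)$ vertices. They conjectured that it is tight in general, that is, that $\sigma(G)=\Omega(\sqrt{\chi(G)\ln\chi(G)})$ for every $G$.

A bound on the average degree cannot prove this, since a complete bipartite graph with $\lfloor t^2/10\rfloor$ vertices on each side has no $K_t$-subdivision when $t$ is large. Im, Kim, Kim, and Liu \cite{IKKL} showed that a graph with no $K_t$-subdivision and average degree close to $t^2$ has a small dense subgraph. However, such subgraphs cannot simply be colored one after another, because a vertex in one may have $\Omega(t^2)$ neighbors in the others. We are not aware of an earlier bound of the form $o(t^2)$ for general graphs. We prove the conjecture, in the stronger setting of list coloring.

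\begin{theorem}\label{thm:main}
There is a constant $C$ such that, for all $t\ge2$, every graph $G$ with no $K_t$-subdivision satisfies
\[
  \chi(G)\le\chi_\ell(G)\le \frac{Ct^2}{\ln t}.
\]
\end{theorem}

The main embedding step adapts the peeling procedure that Fox and Li \cite{FL} introduced for Ramsey numbers of hedgehogs. As in their setting, every vertex we select needs a reservoir, and the reservoirs are too large to be kept disjoint. Following them, we charge a fractional penalty to each vertex of a reservoir, and delete a vertex only when its penalties add up to a constant. The constants and the powers of $\ln t$ below are chosen for convenience.

\section{Coloring graphs with no $K_t$-subdivision}

In this section $G$ is a fixed graph with no $K_t$-subdivision. We assume that $t$ is sufficiently large, since for bounded $t$ the theorem follows from (F1) below. Let
\[
  L=\ln t,\qquad k=\lceil t^2/L^2\rceil,\qquad q=\lceil t^2\exp(-L^{0.01})\rceil .
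\]
All implied constants are absolute. Note that $q$ is smaller than any quantity of the form $t^2L^{-O(1)}$. We use the following known results.

\begin{itemize}
\item[(F1)] A graph with no $K_t$-subdivision has average degree $O(t^2)$ \cite{BT,KS}.
\item[(F2)] Let $H$ have average degree $d$, and let $c(H)$ be the least order of a subgraph with average degree at least $d/100$. If $\tau=\min(d,\sqrt{c(H)/\ln c(H)})$ is large, then $\sigma(H)=\Omega(\tau/(\ln\ln\tau)^6)$ \cite{IKKL}.
\item[(F3)] A graph of average degree at least $4\kappa$ has a $\kappa$-connected subgraph \cite{Mad}. In a $10\kappa$-connected graph, any $\kappa$ disjoint pairs of vertices can be joined by disjoint paths \cite{TW}.
\item[(F4)] A simple graph of minimum degree at least $200t$ has $t$ vertices that are pairwise joined by edge-disjoint paths \cite{DDF}.
\item[(F5)] Keep each vertex of a $\kappa$-connected $n$-vertex graph independently with probability $p$, where $\kappa p^2/\ln n$ is sufficiently large. With probability $1-e^{-\Omega(\kappa p^2)}$, the kept vertices induce an $\Omega(\kappa p^2)$-connected graph \cite{CGG}.
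\item[(F6)] A graph with no $\rho\times\rho$ grid minor has treewidth $\rho^{O(1)}$ \cite{CC}.
\item[(F7)] A graph of treewidth $w$ and maximum degree $\Delta$ has a vertex partition into bags of size $O((w+1)(\Delta+1))$, indexed by the nodes of a forest, such that every edge lies within a bag or joins adjacent bags \cite{DO}.
\end{itemize}

A \emph{$\kappa$-piece} is a $\kappa$-connected subgraph of $G$ with at most $t^2L^2$ vertices.

\begin{lemma}\label{lem:piece}
If $\kappa\ge t^{3/2}$, then every subgraph $H$ of $G$ with average degree at least $400\kappa$ contains a $\kappa$-piece.
\end{lemma}
\begin{proof}
If $c(H)>t^2L^2$, then $\tau\ge t\sqrt L/2$ in (F2), and $\sigma(H)\ge t$. So $H$ has a subgraph with at most $t^2L^2$ vertices and average degree at least $4\kappa$. Now apply (F3).
\end{proof}

\subsection{The special case of small vertex sets}\label{sec:small}

We first consider sets of $t^2L^{O(1)}$ vertices. We divide such a set into blocks so that, apart from a few edges, the neighbors of a typical vertex lie in blocks of total size $O(t^2)$. If every block is colored by independent sets of size $\Omega(L)$, such a vertex sees only $O(t^2/L)$ colors. For blocks whose independent sets are smaller, we need a correspondingly smaller total size. The outcome is Lemma~\ref{lem:small}.

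\subsubsection{Networks}

Fix a parameter $m$ with $t^2L^{-O(1)}\le m\le t^2L^{O(1)}$.

\begin{definition}
A \emph{network} with parameter $d>0$ has a set $T\subset V(G)$ of \emph{tails} and a set $B\subset V(G)$ of \emph{heads}. We regard these as disjoint, so a vertex of $G$ may have two copies. Each head has measure $\mu(v)=1$, and all tails have the same measure $\mu(w)=\mu_0\in(0,1]$. Each pair $(w,v)\in T\times B$ has a weight $\pi(w,v)\ge0$, which is positive only if $wv$ is an edge of $G$. We require
\[
 0<\mu(T\cup B)\le t^2L^{O(1)},\qquad
 \pi(w,v)\le \frac{d\mu_0L^{O(1)}}{t^2},\qquad
 \pi(T,B)\ge d\,\mu(T\cup B).
\]
A \emph{rectangle} is a pair $X\subset T$, $Y\subset B$ with $|Y|\ge q$ and
\[
  \pi(X,Y)\ge d|Y|\left(\frac{\mu(X)}{m}+L^{-0.01}\right).
\]
\end{definition}

Two vertices of a network are neighbors if their pair has positive weight. The bound on the weights has the following consequence.
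\begin{itemize}
\item[$(*)$] If a vertex $z$ sends weight at least $\delta d\mu(z)$ to a set, then its neighbors in that set have measure at least $\delta t^2L^{-O(1)}$.
\end{itemize}
We begin by passing to an expander, in the manner of \cite{KS}.

\begin{lemma}\label{lem:exp}
A network with no rectangle has a set $Z\subset T\cup B$ with the following properties, where $N=\mu(Z)$, $r=\ln(3+N/m)$ and $\eps=1/(100r^2)$.
\begin{enumerate}
\item[(i)] Every $z\in Z$ sends weight at least $d\mu(z)/2$ to $Z$. Moreover, $|Z\cap B|\ge q$ and $N\ge m/3$.
\item[(ii)] If $X\subset Z$ and $\mu(X)\le 2N/3$, then the set $\partial X$ of neighbors of $X$ in $Z\setminus X$ has measure at least $\eps\mu(X)$.
\item[(iii)] If $A\subset Z$ and $\mu(A)\le\eps N/4$, then there is a nonempty $Z'\subset Z\setminus A$ such that every $z\in Z'$ sends weight at least $\eps d\mu(z)/8$ to $Z'$.
\end{enumerate}
\end{lemma}
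\begin{proof}
Write $e(X)$ for the weight inside $X$, and call $e(X)/\mu(X)$ its density. The function $f(x)=2-1/\ln(3+x/m)$ is increasing with values in $(1,2)$. Choose a nonempty $Z$ maximizing its density divided by $f(\mu(Z))$, and let $d'$ be its density. Then $d'\ge d/2$, and no subset of $Z$ has density above $d'$. So every $z\in Z$ sends weight at least $d'\mu(z)$ to $Z$. By $(*)$, the set $Y=Z\cap B$ has at least $q$ vertices. Since $e(Z)\ge d|Y|/2$ and $(Z\cap T,Y)$ is not a rectangle, $N\ge m/3$. This proves (i).

From $N\ge m/3$ we get $f(N)-f(3N/4)\ge1/(40r^2)$. Hence subsets of $Z$ of measure at most $3N/4$ have density at most $(1-\eps)d'$.

In (ii) we may assume that $\mu(X\cup\partial X)\le3N/4$, as otherwise $\mu(\partial X)\ge N/12$. Then
\[
 d'N\le e(X\cup\partial X)+e(Z\setminus X)\le(1-\eps)d'\mu(X\cup\partial X)+d'(N-\mu(X)),
\]
which gives (ii).

For (iii), suppose that $e(Z\setminus A)<\eps d'N/4$. Add vertices of $Z\setminus A$ to $A$, in decreasing order of weight to $A$ per unit of measure, until half of the measure of $Z\setminus A$ has been added. The resulting set has measure at most $(1+\eps/2)N/2$ and weight at least $(1-\eps/4)d'N/2$. Its density exceeds $(1-\eps)d'$, a contradiction. So $Z\setminus A$ has density at least $\eps d/8$, and we take $Z'$ to be a subset of it of maximum density.
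\end{proof}

\subsubsection{The peeling procedure}

We now show that $Z$ cannot be large. The trees in the proof are a variant of the units of Liu and Montgomery \cite{LM}. Their leaf sets overlap, and we control the overlaps by penalties, as in \cite{FL}.

\begin{lemma}\label{lem:peel}
There is an absolute constant $K\ge1$ such that the set $Z$ of Lemma~\ref{lem:exp} satisfies $N\le Jm$, where $J=(Kt^2/m)^2$.
\end{lemma}
\begin{proof}
Since $N/m\ge1/3$, we have $r^7=O(\sqrt{N/m})$. So it is enough to prove $N=O(t^2r^7)$. Suppose that $N\ge C_1t^2r^7$ for a large constant $C_1$, and put
\[
  \delta=\frac{\eps}{8},\qquad b=\frac{\delta m}{32t},\qquad \beta=\frac{\eps N}{128t^2b}.
\]
Then $r=O(\ln L)$, $1\le b\le t^{1.1}$ and $\beta<1$.

A \emph{unit} consists of a head $v$, called its center, $4t$ paths $vw_jv_j$ in $Z$, and pairwise disjoint sets $X_j\subset Z$ of neighbors of $v_j$ with $b\le\mu(X_j)\le2b$. The $8t+1$ \emph{inner} vertices $v,w_j,v_j$ must be copies of distinct vertices of $G$. We call the $v_j$ \emph{tips} and the elements of the $X_j$ \emph{leaves}. Give every vertex of $Z$ penalty $0$, and repeat the following $2t$ times.
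\begin{enumerate}
\item Find a unit among the vertices of $Z$ that have not been deleted.
\item Delete all copies of its inner vertices.
\item Add $\beta$ to the penalty of each of its leaves, and delete every vertex whose penalty is at least $1$.
\end{enumerate}

\emph{The procedure finishes.} The deleted vertices always have measure at most $36t^2+2t\cdot8tb\beta\le\eps N/4$. Take $Z'$ avoiding them from Lemma~\ref{lem:exp}(iii), and let $v$ be a head of $Z'$. We build the paths one at a time inside $Z'$. By $(*)$, we can choose a neighbor $w_j$ of $v$ and a set $Y$ of $q$ neighbors of $w_j$, avoiding copies of the inner vertices chosen so far. The leaves chosen so far for this unit form a set $X$ with $\mu(X)\le8tb=\delta m/4$. As $(X,Y)$ is not a rectangle, $\pi(X,Y)\le\delta d|Y|/2$. So some $v_j\in Y$ sends weight at least $\delta d/2$ to $Z'\setminus X$, and $(*)$ lets us choose $X_j$.

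\emph{Joining the units.} Let $\ell=C_2r^3$, where $C_2$ is a large constant chosen before $C_1$. As long as possible, join two units that are not yet joined by a path of $G$ of length at most $\ell$, which runs between unused tips and whose interior avoids all inner vertices and all earlier paths. Let $A$ be the set of copies in $Z$ of inner vertices and of vertices on these paths. Then $\mu(A)=O(t^2r^3)$.

Let $X$ be a maximal subset of $Z\setminus A$ with $\mu(X)\le2N/3$ and $\mu(\partial X\setminus A)\le\eps\mu(X)/2$. By Lemma~\ref{lem:exp}(ii), $\mu(X)\le2\mu(A)/\eps$. So $A'=A\cup X$ has measure $O(t^2r^5)$, which is less than $\eps N/256$ by the choice of $C_1$. Every nonempty $X'\subset Z\setminus A'$ with $\mu(X')\le N/2$ satisfies
\begin{equation}\label{eq:grow}
  \mu(\partial X'\setminus A')>\eps\mu(X')/2,
\end{equation}
since otherwise we could add $X'$ to $X$.

Call a unit \emph{bad} if its leaves in $A'$ have measure at least $tb$. No penalty exceeds $2$, so there are at most $2\mu(A')/(tb\beta)<t$ bad units. Each of the other units has at least $2t$ unused tips, and their leaves outside $A'$ have measure at least $tb$. By \eqref{eq:grow}, the ball in $Z\setminus A'$ around these leaves has measure greater than $N/2$ once its radius is $O(\eps^{-1}\ln(N/(tb)))=O(r^3)$. Any two such balls meet, and so give an admissible path of length at most $\ell$. Hence any two units that are not bad were joined. The centers of $t$ of them are the branch vertices of a $K_t$-subdivision, a contradiction.
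\end{proof}

In particular, if there is a network with no rectangle, then $J\ge1/3$. In such a network, every $Y\subset Z\cap B$ satisfies
\begin{equation}\label{eq:heads}
  \pi(Z\cap T,Y)\le2dJ(|Y|+q).
\end{equation}
To see this, enlarge $Y$ to size $q$ if necessary, and use that $(Z\cap T,Y)$ is not a rectangle.

\subsubsection{Peeling a near-clique}

Branch vertices that are nearly all adjacent need few paths, a point also exploited in \cite{FLS}. Let $\xi=cJ^{-5}$, where $c>0$ is a sufficiently small constant. A set $S$ is a \emph{near-clique} if each of its vertices is nonadjacent in $G$ to at most $\xi|S|$ other vertices of $S$.

\begin{lemma}\label{lem:near}Let $Z$ be as in Lemma~\ref{lem:exp}, and let $S\subset Z\cap B$ be a near-clique with $|S|\ge t^{3/2}$. There is $X_S\subset Z\cap T$ with $\mu(X_S)\le m$ such that at most $|S|/(10^4J)$ vertices of $S$ send weight more than $d/\sqrt t$ to $Z\setminus X_S$.
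\end{lemma}
\begin{proof}
Suppose not. Put $n=\lceil8Jt\rceil$ and $b=m/(2n)$. We peel off $n$ vertices of $S$ in turn, giving each a private set of neighbors in $Z$ of measure between $b$ and $2b$. The private sets have total measure at most $m$. So, by assumption and $(*)$, there are at least $|S|/(2\cdot10^4J)$ new candidates at every step. One of them is nonadjacent to only $O(\xi Jn)$ of the vertices already chosen, and we take it. The chosen vertices span $O(\xi J^3t^2)$ nonadjacent pairs.

Join as many of these pairs as possible by internally disjoint paths of $G$ of length at most $10$, whose interiors avoid the chosen vertices. Let $A$ be the set of copies in $Z$ of the chosen vertices and of the vertices on these paths. Then $\mu(A)=O(Jt+\xi J^3t^2)$.

Call a tail $w\in Z$ \emph{dead} if it has fewer than $q$ neighbors in $Z\setminus A$. By Lemma~\ref{lem:exp}(i) and $(*)$, a dead tail sends weight at least $d\mu(w)/4$ to $A$. By \eqref{eq:heads}, the dead tails have measure at most $8J(\mu(A)+q)$. Since $m=Kt^2/\sqrt J$ and $c$ is small, $A$ and the dead tails together have measure at most $m/8$. So at least $3n/4$ chosen vertices $v$ have a private neighbor $w_v\notin A$ that is not dead.

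For such a $v$, let $Y$ be the neighborhood of $w_v$ in $Z\setminus A$, and let $X$ be the neighborhood of $Y$ in $Z$. Then $|Y|\ge q$ and $\pi(X,Y)\ge d|Y|/2$. As there is no rectangle, $\mu(X)\ge3m/8$. So the ball of radius $2$ around $w_v$ in $Z\setminus A$ has measure at least $m/4$. A maximal family of disjoint such balls has at most $4J$ members. One member therefore meets the balls of at least $t$ chosen vertices. Any two of these vertices are the ends of a walk of length at most $10$ whose interior avoids $A$. By maximality they are adjacent or already joined, which gives a $K_t$-subdivision.
\end{proof}

\subsubsection{Blocks}

Let $\omega$ be a sufficiently large constant and let $I=\lfloor\log_2(L/\omega)\rfloor$. For $i\ge0$, put
\[
  m_i=\frac{2Kt^2}{4^i},\qquad a_i=\frac{L}{2^i\omega},\qquad s_i=\left\lceil t^{3/2+1/(4i+4)}\right\rceil .
\]

\begin{definition}
For $0\le i\le I$, a \emph{set of level $i$} is a set $U$ of at most $t^2L^{O(1)}$ vertices with a partition into \emph{blocks}, as follows. If $i=0$, all blocks have size $s_0$, except perhaps for one smaller block. If $i\ge1$, all blocks have size $s_i$ and independence number at most $a_i$.
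\end{definition}

Fix such a set for the rest of Subsection~\ref{sec:small}, and take $m=m_i$, so that $J=16^i/4$. When $i=0$ we have $J<1/3$, so every network has a rectangle. We refine the blocks by two operations. The second is in the spirit of Erd\H{o}s and Szemer\'edi \cite{ES}.
\begin{itemize}
\item \emph{Sorting.} Intersect the blocks with the classes of a partition of $U$ into at most $\exp(L^{0.12})$ classes.
\item \emph{Splitting}, used only when $i\ge1$. Take a block $S$ of size at least $s_{i+1}$ that is not a near-clique, and a vertex $v\in S$ with more than $\xi|S|$ non-neighbors in $S\setminus\{v\}$. Divide $S$ into these non-neighbors and the rest.
\end{itemize}

\begin{lemma}\label{lem:count}
After at most $(\ln L)^3$ sortings and any number of splittings, there are at most $t^2e^{-\sqrt L}/s_{i+1}$ blocks.
\end{lemma}
\begin{proof}
A block is determined by the original block containing it, its class in each sorting, and the sequence of sides that it took in the splittings. Passing to the non-neighbors lowers the independence number, so it happens at most $a_i$ times. Passing to the rest multiplies the size by at most $1-\xi$, so it happens at most $2L/\xi$ times. The number of sequences is thus $1$ if $i=0$, and otherwise at most
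\[
  \left(\frac{3eL}{\xi a_i}\right)^{a_i}=\exp\left(\frac{L}{2^i\omega}\,O(i+\ln\omega)\right).
\]
Let $\eta=1/(8(i+1)(i+2))$. As $\omega$ is large and $i=O(\ln L)$, each original block yields at most $t^{\eta}$ blocks. Also $s_{i+1}/s_i\le2t^{-2\eta}$. So the number of blocks is at most $t^{2-\eta}L^{O(1)}/s_{i+1}$, which suffices.
\end{proof}

We shall sort only $O((\ln L)^2)$ times. Hence the blocks of size less than $s_{i+1}$ always have total size at most $q$.

\subsubsection{Covering the edges}

Call $\Gamma\subset U\times U$ a \emph{block relation} if $\Gamma(w)=\{v:(w,v)\in\Gamma\}$ is a union of blocks for every $w$. This property is preserved by refinement. We write $\Gamma[W]=\Gamma\cap(W\times W)$.

\begin{lemma}\label{lem:cover}
Let $W$ be a nonempty union of blocks. Let $\pi$ give weights in $[0,L^{O(1)}]$ to the ordered pairs of adjacent vertices in $W$, with total $E\ge m|W|$. After one sorting and some splittings, there is a block relation $\Phi\subset W\times W$ with $O(m|W|)$ pairs and weight at least $0.99E$.
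\end{lemma}
\begin{proof}
Let $\gamma>0$ be a small constant, fixed below, and let $B_1=W$. At the start of stage $j$, give each vertex of $B_j$ penalty $0$. A vertex is \emph{frozen} once its penalty reaches $1$. While the pairs ending at unfrozen vertices of $B_j$ have weight at least $\gamma E$, do the following.
\begin{enumerate}
\item Form the network whose tails are $W$ and whose heads are the unfrozen vertices of $B_j$, with $\mu_0=|B_j|/|W|$ and $d=\gamma E/(2|B_j|)$. It is a network because $d\mu_0=\gamma E/(2|W|)\ge\gamma m/2$.
\item Let $(X,Y)$ be a rectangle if there is one. Otherwise let $(X,Y)=(Z\cap T,Z\cap B)$, with $Z$ from Lemma~\ref{lem:exp}. Call $(X,Y)$ a \emph{region}, and record its current weight.
\item Set $\pi$ to zero on $X\times Y$, and add $L^{-0.1}$ to the penalty of each vertex of $Y$.
\end{enumerate}
Let $B_{j+1}$ be the set of vertices frozen in stage $j$.

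A region has weight at least $d|Y|L^{-0.01}$. So the sets $Y$ of stage $j$ have total size at most $2L^{0.01}|B_j|/\gamma$, and $|B_{j+1}|\le L^{-0.08}|B_j|$. After $C_0=O(1)$ stages, where $C_0$ does not depend on $\gamma$, the pairs ending in $B_{C_0+1}$ have weight at most $E/1000$, and we stop. Taking $\gamma=1/(1000C_0)$, the regions receive all but $E/500$ of the weight.

Each vertex lies in $O(L^{0.1})$ of the sets $Y$. These sets have size at least $q$, so there are at most $\exp(2L^{0.01})$ of them. We may therefore sort by membership in them. If $i\ge1$, we then split until every block of size at least $s_{i+1}$ is a near-clique.

For a rectangle, put $X\times Y$ into $\Phi$. For a region of the second kind, put $X_S\times S$ into $\Phi$ for each block $S\subset Y$ of size at least $s_{i+1}$. Here $X_S$ comes from Lemma~\ref{lem:near}, applied to the network in which the region was found. By \eqref{eq:heads}, the weight of this region outside $\Phi$ is at most
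\[
  2dJ\left(\frac{|Y|}{10^4J}+2q\right)+\frac{d|Y|}{\sqrt t}\le\frac{d|Y|}{4000},
\]
where we used $|Y|\ge t^2L^{-O(1)}$, which follows from $(*)$. The region has weight at least $d|Y|/2$. Summing over the regions, $\Phi$ has weight at least $0.99E$.

Finally, a region of either kind and of weight $x$ contributes at most $2mx/(d\mu_0)=4m|W|x/(\gamma E)$ pairs. So $|\Phi|\le4m|W|/\gamma$.
\end{proof}

To pass from most of the weight to nearly all of the edges, we use multiplicative weights, as in boosting \cite{FrS}. An edge $wv$ of $G[U]$ is \emph{lost at $w$} if $(w,v)\notin\Gamma$.

\begin{lemma}\label{lem:halve}
There is a constant $C_3$ with the following property. Let $\Gamma$ be a block relation and $W$ a union of blocks with $|\Gamma[W]|>C_3m|W|$. After $O(\ln L)$ sortings and some splittings, we can delete at least half of $\Gamma[W]$ so that $\Gamma$ remains a block relation and at most $t^2/L^3$ further edges are lost at each vertex.
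\end{lemma}
\begin{proof}
Choose $M=L^{O(1)}$ with $M\ge2$ and $2|U|/M\le t^2/L^3$. A \emph{bundle} is a set $\{w\}\times S\subset\Gamma[W]$, where $S$ is one of the present blocks. Delete the bundles that contain fewer than $|S|/M$ edges. Let $E$ be the number of remaining pairs in $\Gamma[W]$. We may assume that $E\ge C_3m|W|/2$.

We apply Lemma~\ref{lem:cover} in $\tau=\lceil4\ln M\rceil$ rounds. Let $x(w,v)$ count the rounds so far in which $(w,v)\in\Phi$. In each round, each bundle $\{w\}\times S$ divides weight $|S|$ among its edges in proportion to $2^{-x(w,v)}$. The weights are at most $M2^\tau=L^{O(1)}$, and their total is $E$.

Call a bundle \emph{unlucky} if, on average over the rounds, $\Phi$ misses more than a tenth of its weight. The unlucky bundles contain at most $E/10$ pairs. If $\Phi$ contains a fraction $y$ of the weight of a bundle, then the sum of $2^{-x}$ over its edges is multiplied by $1-y/2$. So, for every other bundle, this sum ends at most $|S|e^{-0.45\tau}$. At most $|S|e^{-0.45\tau}2^{\tau/4}\le|S|/M$ of its edges then have $x<\tau/4$.

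In $\Gamma[W]$, keep only the unlucky bundles and the pairs with $x\ge\tau/4$. The result is a block relation for the refined blocks. It has at most $E/10+O(m|W|)\le E/2$ pairs in $W$ if $C_3$ is large, and at most $2|W|/M$ further edges are lost at any vertex.
\end{proof}

\begin{lemma}\label{lem:small}
The blocks of a set $U$ of level $i$ have a refinement into at most $t^2e^{-\sqrt L}/s_{i+1}$ blocks, with a block relation $\Gamma$ such that $|\Gamma[W]|=O(m_i|W|)$ for all $W\subset U$, and at most $k$ edges are lost at each vertex.
\end{lemma}
\begin{proof}
Start with $\Gamma=U\times U$ and $W=U$. While $|W|>m$, apply Lemma~\ref{lem:halve} if $|\Gamma[W]|>C_3m|W|$. Otherwise at least half of the vertices of $W$ lie in at most $4C_3m$ pairs of $\Gamma[W]$. In that case, remove them from $W$ and sort by membership in $W$.

Each step halves $|\Gamma[W]|$ or $|W|$, so there are $O(\ln L)$ steps. Hence at most $k$ edges are lost at each vertex, and Lemma~\ref{lem:count} applies. In the order of removal, every vertex lies in $O(m)$ pairs of $\Gamma$ with later vertices, which gives the bound for all subsets.
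\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\subsubsection{Proof outline}

We first show that, after discarding a sparse set of edges, $G$ consists of parts of size $t^2L^{O(1)}$ arranged along a forest. For this we extract many pieces and study how they overlap. Extracting small, highly connected subgraphs is an idea that we borrow from the work of Norin, Postle, and Song \cite{NPS} on minors. We then divide each part into levels, apply Lemma~\ref{lem:small} to each level, and color the blocks in a suitable order.

\subsubsection{Basic facts about linking}

Let $\kappa\ge t^{3/2}$, and consider $\nu$ disjoint $\kappa$-connected subgraphs of $G$. A \emph{link} is a path of length $2$ whose ends lie in two different subgraphs and whose middle vertex lies in none. Consider a family of vertex-disjoint links, at most $\kappa/100$ of which meet any one subgraph. Let $Q$ be the multigraph with the subgraphs as nodes and the links as edges.

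\begin{lemma}\label{lem:link}
\begin{enumerate}
\item[(i)] There are no nodes $x_1,\dots,x_t$ of $Q$, each node occurring at most $\kappa/(100t)$ times, such that the pairs $x_a,x_b$ with $a<b$ are joined by edge-disjoint, possibly trivial, paths.
\item[(ii)] If $1\le h\le\kappa/(100t)$ is an integer and any two nodes are joined by at most $h^2$ links, then there are at most $200th\nu$ links.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Otherwise, choose a branch vertex in each $x_a$, together with $t-1$ neighbors of it in $x_a$. We can make all of these vertices distinct from each other and from the ends of the links. The paths of $Q$ now prescribe at most $\kappa/100$ disjoint pairs of vertices to be joined inside each subgraph. Each subgraph is still $(\kappa/2)$-connected without its branch vertices, so (F3) joins these pairs. This gives a $K_t$-subdivision.

(ii) Replace each node by $h$ copies, and distribute the links among distinct pairs of copies to form a simple graph. With more than $200th\nu$ edges, it has a subgraph of minimum degree at least $200t$. The paths given by (F4) project to edge-disjoint walks in $Q$, contradicting (i).
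\end{proof}

\subsubsection{Bounding the maximum degree}

\begin{lemma}\label{lem:unbal}
If $B$ and $T$ are disjoint vertex sets and every vertex of $T$ has at least $k$ neighbors in $B$, then $|T|\le L^{600}|B|$.
\end{lemma}
\begin{proof}
We first note that $|T|=O(t^2|B|)$, even if we only assume $t$ neighbors. Assign to each vertex of $T$ in turn an unused pair of its neighbors in $B$. This is always possible, since $t$ vertices with all pairs used would give a $K_t$-subdivision. The used pairs form a graph on $B$ with no $K_t$-subdivision, and (F1) applies.

Suppose that $|T|>L^{600}|B|$, and let $k_1=k/(4L)$. If there is $B'\subset B$ with $|B'|\le|B|/4$ such that at least half of $T$ has fewer than $k_1$ neighbors in $B\setminus B'$, replace $B$ by $B'$ and $T$ by these vertices. This at least doubles $|T|/|B|$ and lowers the degrees by at most $k_1$. By the first paragraph, it can happen fewer than $3L$ times. So we may assume that there is no such $B'$.

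Let $\kappa=\lfloor k_1/10^4\rfloor$. Take a maximal family of disjoint $\kappa$-pieces in the bipartite graph between $B$ and $T$. There are $\nu\le|B|/\kappa$ of them, with $O(L^5|B|)$ vertices in all. By Lemma~\ref{lem:piece}, the rest of the bipartite graph has at most $k_1|T|/25$ edges. So at most $2|T|/25$ of its vertices in $T$ have degree at least $k_1/2$ in it.

Let $h=\lfloor t/L^{20}\rfloor$. Take a maximal family of disjoint links with middle vertices in $T$, subject to having at most $\kappa/100$ at each piece and at most $h^2$ between any two pieces. By Lemma~\ref{lem:link}(ii), there are $O(L^{-17}|B|)$ links. The pieces that meet $\lfloor\kappa/100\rfloor$ links therefore have $O(L^{-12}|B|)$ vertices. Let $B'$ consist of their vertices in $B$ and the ends of all links. Then $|B'|\le|B|/4$. So at least $|T|/3$ vertices $y\in T$ lie in no piece or link, and have at least $k_1/2$ neighbors in $B\setminus B'$ that lie in pieces.

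For each such $y$, any two of the pieces containing these neighbors are joined by $h^2$ links, by maximality. So there are at most $1+\kappa/(100h^2)\le L^{37}$ such pieces, and $y$ has at least $L^{-43}|P|$ neighbors in one piece $P$. By averaging, a single piece $P$ serves a set $T'$ of at least $|T|/(3\nu)\ge t^2L^{596}$ vertices $y$.

We finish by dependent random choice \cite{FS}. Pick $j=\lfloor L/(100\ln L)\rfloor$ independent uniform vertices of $T'$. By convexity, their common neighborhood in $P$ has expected size at least $L^{-43j}|P|\ge t^{3/2}$. The expected number of pairs in it with fewer than $t^2$ common neighbors in $T'$ is at most $|P|^2L^{-596j}<1$. So there are $t$ vertices of $P$ any two of which have $t^2$ common neighbors in $T'$. Joining them greedily gives a $K_t$-subdivision.
\end{proof}

Call a set of edges \emph{sparse} if every vertex set $W$ spans $O(k|W|)$ of them. The next argument is of a kind used in defective coloring \cite{OOW}.

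\begin{lemma}\label{lem:degree}
We can delete a sparse set of edges from $G$ so that the maximum degree becomes at most $t^2L^{601}$.
\end{lemma}
\begin{proof}
Let $B$ be the set of vertices whose current degree is larger, and let $T$ be the set of other vertices that currently have at least $k$ neighbors in $B$. By Lemma~\ref{lem:unbal} and (F1), $B\cup T$ spans $O(t^2L^{600}|B|)$ edges. So, if $B\neq\emptyset$, some $y\notin B\cup T$ has a neighbor in $B$. Delete the edges from $y$ to $B$, orient them away from $y$, and repeat. As $B$ only shrinks, no vertex is used twice as $y$. The deleted edges thus have an orientation with out-degrees less than $k$.
\end{proof}

\subsubsection{Dividing the graph into small parts}

\begin{lemma}\label{lem:forest}
There is a partition of $V(G)$ into parts of size $t^2L^{O(1)}$, indexed by the nodes of a forest of maximum degree $L^{O(1)}$, such that the edges joining distinct nonadjacent parts form a sparse set.
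\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:degree}, and take a maximal family $\mathcal P$ of edge-disjoint $k$-pieces in the remaining graph. By Lemma~\ref{lem:piece}, the edges outside the pieces form a sparse set. Each vertex lies in at most $D=L^{603}$ pieces.

\emph{Making the pieces disjoint.} Let $\mathcal X$ be any family of subsets of pieces, each of size at least $t$, with each vertex in at most $D^2$ of them. Independently for each vertex, assign it to each of its pieces with probability $1/(2D)$, and otherwise call it \emph{free}. Let $P^*$ be the subgraph of $P$ induced by the vertices assigned to $P$. For a suitable $\kappa=\Theta(k/D^2)$, we ask that
\begin{itemize}
\item each $P^*$ is $\kappa$-connected;
\item each vertex of each $P$ has at least $\kappa$ neighbors in $P^*$;
\item at least a quarter of each set in $\mathcal X$ is free.
\end{itemize}
By (F5) and the Chernoff bound, each requirement fails with probability $e^{-\Omega(t)}$. Each depends on $t^{O(1)}$ others, so the local lemma gives an assignment satisfying them all.

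A free vertex of $P\cap P'$ can be the middle of a link between $P^*$ and $P'^*$. Given distinct middle vertices, with at most $\kappa/100$ intended for each piece, we can choose the ends greedily to make the links disjoint.

Let $h=\lfloor t/L^{C_4}\rfloor$ for a large constant $C_4$. Call two distinct pieces \emph{near} if they share at least $h^2$ vertices, and \emph{far} otherwise. The graph $R$ of near pairs has maximum degree at most $\Delta=t^2L^2D/h^2=L^{O(1)}$.

\emph{Far pairs.} We claim that every nonempty $\mathcal Q\subset\mathcal P$ contains a piece $P$ that shares at most $k/D$ vertices in total with the pieces of $\mathcal Q$ far from it. Otherwise, let $\mathcal X$ consist of these sets of shared vertices, one for each $P\in\mathcal Q$. At least $|\mathcal Q|k/(4D^2)$ free vertices then lie in a far pair from $\mathcal Q$. Choosing one such pair for each gives a multigraph on $\mathcal Q$ with multiplicities below $h^2$ and degrees at most $t^2L^2$. Divide its edges into at most $2t^2L^2$ matchings, and keep the $\lfloor\kappa/100\rfloor$ largest. We obtain at least $|\mathcal Q|t^2L^{-O(1)}$ links, where the exponent does not depend on $C_4$. For large $C_4$ this contradicts Lemma~\ref{lem:link}(ii).

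By the claim, we can order $\mathcal P$ so that each piece shares at most $k/D$ vertices with later pieces far from it. \emph{Trim} each piece by removing these vertices. Orient each edge removed from a piece towards an end that was removed from that piece. The out-degrees are at most $D\cdot k/D=k$, so these edges form a sparse set. Any two trimmed pieces that meet are adjacent in $R$.

\emph{Near pairs.} Now let $\mathcal X$ consist of the intersections of near pairs. A vertex lies in at most $D^2$ of them. So, by Hall's theorem, we can give every edge of $R$ its own
\[
  g=\left\lfloor\min\left(\frac{h^2}{4D^2},\frac{\kappa}{100\Delta}\right)\right\rfloor\ge t^2L^{-O(1)}
\]
links. Suppose that $R$ has a $\rho\times\rho$ grid minor, where $\rho=\lceil8t^2/g\rceil$. Then $R$ has $\rho$ disjoint connected subgraphs called rows, and $\rho$ disjoint connected subgraphs called columns, such that every row meets every column. Index both modulo $\rho$, and fix one node in each row. For $1\le a\le t$, let $x_a$ be the fixed node of row $a$. Join $x_a$ to $x_b$ by a path inside the union of rows $a$ and $b$ and column $a+b$. Every row and every column is used at most $t\lceil t/\rho\rceil$ times, so every edge of $R$ is used at most $2t\lceil t/\rho\rceil\le g$ times. Each node occurs at most $\lceil t/\rho\rceil\le\kappa/(100t)$ times. This contradicts Lemma~\ref{lem:link}(i). By (F6), $R$ has treewidth $L^{O(1)}$.

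\emph{The partition.} Let $R^2$ join the pieces at distance at most $2$ in $R$. It has maximum degree $L^{O(1)}$. It also has treewidth $L^{O(1)}$, as we see by replacing each bag in a tree decomposition of $R$ with its closed neighborhood. Apply (F7) to $R^2$, and delete the forest edges that represent no edge of $R^2$. The forest then has maximum degree $L^{O(1)}$.

Give each vertex of $G$ that lies in a trimmed piece one such piece as its home. The parts are the sets of vertices whose homes lie in a common bag, together with an isolated singleton for each vertex with no home. The two ends of an edge of a trimmed piece have homes that are equal or adjacent in $R^2$. All other edges lie in one of our three sparse sets.
\end{proof}

\subsubsection{The coloring procedure}

Give every vertex a list of $\Lambda=\lfloor Ct^2/L\rfloor$ colors, where $C$ is a large constant. Take the partition from Lemma~\ref{lem:forest}, and root each tree of its forest. Call an edge \emph{stray} if it joins distinct nonadjacent parts.

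\emph{Levels.} In each part, for $i=I,I-1,\dots,1$ in turn, remove as many disjoint sets of size $s_i$ and independence number at most $a_i$ as possible. These are the blocks of a set of level $i$. The remaining vertices form a set of level $0$. By maximality, and because $a_{I+1}<1$, we have the following.
\begin{itemize}
\item[$(**)$] Any $s_{i+1}$ vertices of one of these sets of level $i$ contain an independent set of size greater than $a_{i+1}$.
\end{itemize}
Apply Lemma~\ref{lem:small} to each set, and let $\Gamma$ be the union of the resulting relations. From now on, blocks are the refined ones.

\emph{Separating the lists.} Independently, each part gives each color the label $i$ with probability $2^{-i-3}$, for $0\le i\le I$, and otherwise leaves it unlabeled. A vertex of level $i$ keeps the colors in its list that have label $i$ in its own part and are unlabeled in the parent part, if there is one. By the Chernoff bound, it keeps at least $\Lambda_i=\lceil2^{-i-5}\Lambda\rceil$ colors with probability at least $1-e^{-t}$. Each of these events depends on $t^{O(1)}$ others, so by the local lemma we may assume that they all hold. Shorten the lists to exactly $\Lambda_i$ colors. Now the ends of an edge have disjoint lists, unless the edge is stray or lies inside one level of one part.

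\emph{Ordering.} For $W\subset V(G)$ and $w\in W$ of level $i$, define the cost of $w$ in $W$ as
\[
  \frac{|\Gamma(w)\cap W|}{m_i}+\frac{\#\{v\in W: wv\text{ is stray or is lost at }w\}}{k}.
\]
By Lemmas~\ref{lem:small} and~\ref{lem:forest}, the average cost in any nonempty $W$ is at most a constant $C_5$. So there is a block $S$ meeting $W$ such that at least half of $S\cap W$ has cost at most $2C_5$. Starting from $W=V(G)$, repeatedly remove the vertices of cost at most $2C_5$ in such a block, and call them a \emph{batch}. Each block is divided into at most $3L$ batches, each of size at most $s_0$.

\emph{Coloring.} We color the batches in the reverse order of removal. Let $Y$ be a batch in a set $U$ of level $i$. A color is \emph{available} to $w\in Y$ if it is in the list of $w$ and is not used on a neighbor of $w$ in a previously colored batch. We maintain the following for each colored batch $Y$.
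\begin{itemize}
\item[$(\dagger)$] The vertices of $Y$ are of two types. Those of the first type use at most $|Y|/a_{i+1}$ colors. For every $u\in U$, at most $8s_{i+1}$ vertices of the second type have a color from the list of $u$.
\end{itemize}

Let $Y$ be the next batch, let $w\in Y$, and let $W$ be the set from which $Y$ was removed. We count the colors in the list of $w$ that are not available. Stray edges and edges lost at $w$ account for at most $2C_5k$ of them. Neighbors of the first type in $\Gamma(w)$ account for at most $|\Gamma(w)\cap W|/a_{i+1}\le2C_5m_i/a_{i+1}$, because $\Gamma(w)$ is a union of blocks. Vertices of the second type in $U$ account for at most
\[
  8s_{i+1}\cdot3L\cdot\frac{t^2e^{-\sqrt L}}{s_{i+1}}\le k .
\]
As $2^i\le L$, the total is $O(2^{-i}t^2/L)$, with a constant independent of $C$. For large $C$, at least $\Lambda_i/2$ colors are therefore available to each $w\in Y$.

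While some color not yet used in $Y$ is available to at least $s_{i+1}$ uncolored vertices of $Y$, give it to an independent set of more than $a_{i+1}$ of them. Such a set exists by $(**)$. These are the vertices of the first type.

Color the remaining vertices of $Y$ one at a time, each with a uniformly random available color not yet used in $Y$. There are always at least $\Lambda_i/2-s_0\ge\Lambda_i/4$ choices. Fix $u\in U$. For a remaining vertex $v$, let $x_v$ be the number of colors in the list of $u$ that are available to $v$ and were not used on the first type. Each such color is available to fewer than $s_{i+1}$ remaining vertices, so $\sum_vx_v\le s_{i+1}\Lambda_i$. Whatever the earlier choices, $v$ takes a color from the list of $u$ with probability at most $4x_v/\Lambda_i$. These bounds sum to at most $4s_{i+1}$. By the Chernoff bound and a union bound over $u\in U$, some outcome satisfies $(\dagger)$.

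Within a batch, each color is used on an independent set, and only available colors are used. So the procedure gives a proper coloring of $G$ from the lists, which proves Theorem~\ref{thm:main}. \qed

\end{document}
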